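\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{conventions}[equation]{Conventions}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\ovk}{\overline K}
\newcommand{\Acr}{\mathbf A_{\rm cr}}
\newcommand{\Bdr}{\mathbf B^+_{\rm dR}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\rg}{\mathrm R\Gamma}
\newcommand{\sP}{\mathcal P}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
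\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{On universality of $p$-adic period rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic form of the Kontsevich--Zagier period conjecture: every congruence between $p$-adic periods follows from bilinearity, change of variables, and Stokes' formula. More precisely, these three rules give a presentation of Fontaine's ring $\Acr/p^n$. Hence every theory of integration modulo $p^n$ on projective pairs, whatever its ring of values, is obtained from Fontaine's in a unique way. With rational coefficients, we identify $\Bdr$ with the completion of a space of formal periods for a topology defined by integral models.

We also show that the ring cannot be made smaller in the case of good reduction: $\Acr/p$ is generated by the periods of smooth projective schemes over the Witt vectors.
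\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A $p$-adic period morphism allows one to integrate a de Rham class along an \'etale cycle, the integral being an element of one of Fontaine's rings. Such morphisms have been built by syntomic \cite{FM}, \cite{Ts}, almost \'etale \cite{Fa}, $K$-theoretical \cite{N1}, and $h$-local \cite{B1}, \cite{B2}, \cite{Bh1} methods. Nizio{\l} \cite{N2}, \cite{N3} proved that these constructions agree, and Gilles \cite{Gi} added further ones to the list. In these uniqueness theorems the ring of periods is given in advance. Two questions remain.
\begin{itemize}
\item Is the ring itself forced by geometry, or could another ring carry a different theory of integration?
\item What are the relations between the integrals?
\end{itemize}
Over $\mathbf C$, the conjecture of Kontsevich and Zagier \cite{KZ} predicts that all relations between periods follow from three formal rules. We prove the $p$-adic statement, with congruences in place of equalities. It answers both questions.

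Let $R$ be an excellent domain of characteristic $0$. The main cases are $R=\Z$ and $R=W$, the ring of Witt vectors of a perfect field $k$ of characteristic $p$. Let $K$ be the fraction field of $R$ and let $V$ be the integral closure of $R$ in $\ovk$. Fix $n\geq1$ and $m\in\{1,2,\dots,\infty\}$. For a scheme $X$ set
$$D(X)=\rg(X,\dR_{X/\Z}/F^m)\otimes^L\Z/p^n .$$
Here $\dR$ is the derived de Rham complex (not completed), $F^m$ is its Hodge filtration, and $F^\infty=0$. If $m=\infty$ and $X$ is smooth over $W$, this is the usual de Rham cohomology modulo $p^n$. Set $A=H^0D(\Spec V)$. For $R=W$ we have $A=\Acr/(p^n,F^m)$.

A {\em projective pair} $(X,Y)$ consists of a projective $R$-scheme and a closed subscheme. Let $D(X,Y)$ be the fiber of $D(X)\to D(Y)$, and let
$$H_i(X,Y)=\Hom(H^i_{\et}(X_{\ovk},Y_{\ovk};\Z/p^n),\Z/p^n).$$
For $R=\Z$ this is the singular homology of the pair of complex points. The group $\sP$ of {\em formal periods} is generated by the symbols
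$$[X,Y,\gamma,\omega],\qquad \gamma\in H_i(X,Y),\quad\omega\in H^iD(X,Y),\quad i\in\Z,$$
subject to the rules of Kontsevich and Zagier:
\begin{enumerate}
\item[(R1)] the symbol is additive in $\gamma$ and in $\omega$;
\item[(R2)] $[X,Y,f_*\gamma,\omega]=[X',Y',\gamma,f^*\omega]$ for $f:(X',Y')\to(X,Y)$;
\item[(R3)] $[X,Y,\gamma,\delta\omega]=[Y,Z,\partial\gamma,\omega]$ for $Z\subset Y\subset X$.
\end{enumerate}
Integration defines a homomorphism $\per:\sP\to A$ (Section \ref{sec-per}). For $R=W$ it is given by Beilinson's period morphism.

\begin{theorem}\label{main1}
The homomorphism $\per:\sP\to A$ is an isomorphism. In particular, for $R=W$ and $m=\infty$, the rules {\rm(R1)--(R3)} give a presentation of $\Acr/p^n$.
\end{theorem}

Thus a linear relation between crystalline periods of integral classes holds if and only if, modulo each $p^n$, it is a consequence of the three rules. Another way to read the theorem is as a uniqueness statement in which the ring is allowed to vary.

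\begin{corollary}\label{univ}
Let $B$ be an abelian group and let $(\gamma,\omega)\mapsto\int_\gamma\omega\in B$ be any assignment on projective pairs that satisfies {\rm(R1)--(R3)}. There is a unique homomorphism $u:A\to B$ such that $\int=u\circ\per$. It is determined by the integrals in degree $0$ on finite $R$-schemes. If $B$ is a ring and integration over each $\ovk$-point of a finite $R$-scheme is a ring homomorphism, then so is $u$.
\end{corollary}

The assignment is only given on cohomology groups. Nothing is assumed about Chern classes, Frobenius, or the Galois action.

The second theorem concerns rational coefficients. Let $R=W$. Let $\sP_{\Q}$ be the $\Q_p$-vector space defined by the same rules, with $\Q_p$-bilinearity in (R1), using projective pairs over $K$, \'etale homology with coefficients in $\Q_p$, and algebraic de Rham cohomology. A projective model of $(X,Y)$ over $W$ defines a lattice in $H^i_{\dR}(X,Y)/F^m$, the image of the cohomology of its truncated derived de Rham complex (Section \ref{sec-dR}). For finite $m$, let $\sL_m\subset\sP_{\Q}$ be the subgroup generated by the symbols in which $\gamma$ is integral and $\omega$ is integral modulo $F^m$ for some model.

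\begin{theorem}\label{main2}
The de Rham period morphism induces an isomorphism
$$\varprojlim_{m,n}\ \sP_{\Q}/p^n\sL_m\ \xrightarrow{\ \sim\ }\ \Bdr .$$
In particular, a formal period has value $0$ in $\Bdr$ if and only if it lies in $p^n\sL_m$ for all $m$ and $n$.
\end{theorem}

In Theorem \ref{main1} surjectivity is easy, because ramified finite schemes are allowed. One could hope that a smaller ring suffices for smooth schemes over $W$, which is the setting of Grothendieck's problem of the mysterious functor. The third theorem excludes this.

\begin{theorem}\label{main3}
The group $\Acr/p$ is generated by the periods $\int_\gamma\omega$, where $X$ is smooth and projective over $W$, $\gamma\in H_i(X_{\ovk},\F_p)$, and $\omega\in H^i_{\dR}(X_k/k)$.
\end{theorem}

By Nakayama's lemma, a homomorphism from a $p$-adically complete ring to $\Acr$ is therefore surjective as soon as its image modulo $p$ contains these periods.

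\begin{remark}
The completion in Theorem \ref{main2} is necessary: the map $\sP_{\Q}\to\Bdr$ is not injective. Take an elliptic curve over $\Q_p$ with good ordinary reduction and without complex multiplication. Let $\gamma\neq0$ come from its formal group and let $\omega\neq0$ lie in the unit root line. The period of $(\gamma,\omega)$ is zero. Now embed $\overline{\Q}_p$ in $\mathbf C$. Every complex point $g$ of the Tannakian group of mixed Hodge structures gives a linear form $(\gamma,\omega)\mapsto\int_{g\gamma}\omega$ on $\sP_{\Q}$, and $g$ can act on $H_1$ by any element of $\mathrm{GL}_2(\mathbf C)$. So the symbol is not zero.
\end{remark}

\begin{remark}
The closest earlier results are the Poincar\'e Lemmas of Beilinson \cite{B1}, \cite{B2} and Bhatt \cite{Bh1}, and their use by Nizio{\l} \cite{N3} to reduce the comparison of period morphisms to dimension $0$. That argument applies to natural morphisms of complexes, and Proposition \ref{poincare} is a version of it. What we add for Theorem \ref{main1} is a way to carry out the reduction using only the three rules, on cohomology groups of pairs. The essential outside input is Bhatt's vanishing theorem \cite{Bh3}. Theorem \ref{main2} uses, and extends to all degrees, Colmez's description of $\Bdr$ as a completion of $\ovk$ \cite{Co}.

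Formal periods are due to Kontsevich and Nori; see \cite{HM}. Nori's description of torsion motives as Galois modules \cite{No} is an analog of Theorem \ref{main1} with \'etale cohomology on both sides. Other kinds of $p$-adic periods, and period conjectures for them, are studied by Ancona--Fr\u{a}\c{t}il\u{a} \cite{AF} and Ayoub \cite{Ay}, and for $1$-motives by Mohajer \cite{Mo} and Sefzig \cite{Sf}.

Our results say nothing about the conjecture for complex periods. The relations we produce pass through singular schemes, and we do not know whether relations between periods of smooth $W$-schemes can be derived using smooth $W$-schemes only. Theorem \ref{main3} is proved only modulo $p$.
\end{remark}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
In topology one can compute $\int_\gamma\omega$ by cutting $\gamma$ into simplices and applying Stokes' formula repeatedly. We imitate this. We choose a hypercovering of $X$ by absolute integral closures and form its geometric realization, with the perfectoid projective space of dimension $k$ in the role of the $k$-simplex. (Gluing of this kind goes back to the polyhedral varieties of Carlson \cite{Ca}.) The result is a limit of projective schemes, and $\gamma$ lifts to it. Derived de Rham cohomology does not satisfy excision in general, but on this scheme it is built from coherent cohomology, which does. So we can move $\omega$ to the top cells. After $i$ applications of (R3) we arrive at a point. For Theorem \ref{main2} we show that each class chosen along the way lifts to characteristic $0$.

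\subsection{Proof of Theorem \ref{main3}}
Let $g$ be an Eisenstein polynomial over $W$ and let $q$ be a large power of $p$. The hypersurface
$$g(x_1\cdots x_q)+x_1+\dots+x_q=0$$
is smooth over $W$ near the origin. An elementary abelian group of order $q$ permutes the variables and has a fixed point $(\alpha,\dots,\alpha)$ with $\alpha^q$ close to a root of $g$. We make the hypersurface smooth everywhere, localize its equivariant de Rham cohomology at the fixed points as in Quillen \cite{Qu}, and replace the quotient stack by a Godeaux--Serre variety.

\begin{conventions}
All schemes are quasi-compact and separated; many are not noetherian. Limits of schemes are cofiltered, with affine transition maps. For a $V$-scheme $X$ we write $X_\eta=X\otimes_V\ovk$. For a profinite set $S$, $\sC(S,B)$ is the group of locally constant functions $S\to B$. Complexes are objects of the derived $\infty$-category.
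\end{conventions}

\section{Preliminaries}
In this section we reduce the computation of $D$ to coherent cohomology for a class of very ramified schemes, show that there are enough of them, and define the period morphism.

\subsection{Derived de Rham cohomology}\label{sec-ddr}
We use the following facts from \cite[Sec. 2, 3, 9]{Bh1}.
\begin{enumerate}
\item The functor $D$ turns limits of schemes into colimits.
\item Let $n=1$ and let $X$ be $p$-torsion free, with reduction $X_1$. Then $D(X)$ has a functorial multiplicative filtration with graded pieces
$$\rg(X_1,\wedge^jL_{X_1/\F_p})[-j],\qquad 0\leq j<m.$$
For $m<\infty$ this is the finite Hodge filtration. For $m=\infty$ it is the increasing and exhaustive conjugate filtration $\Fil_j$.
\item For $R=W$ we have $D(\Spec V)=\Acr/(p^n,F^m)$.
\end{enumerate}

Fix compatible $p$-power roots of $p$ in $V$. Set $V_0=\Z[p^{1/p^\infty}]$ and $\varpi=p^{1/p}$.

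\begin{definition}
A $V$-scheme $X$ is {\em admissible} if it has an integral $R$-morphism to some $\PP^r_R$. It is {\em preperfectoid} if it is admissible and $p$-torsion free, and the $p$-th power map $\sO_X/\varpi\to\sO_X/p$ is an isomorphism. A pair $(X,Y)$, with $Y$ closed in $X$, is admissible or preperfectoid if both schemes are.
\end{definition}

For an admissible pair we define $H_i(X,Y)$ using $(X_\eta,Y_\eta)$. For a preperfectoid pair with ideal $I_Y$ we set $\Coh(X,Y)=\rg(X,I_Y/p)$. This is the fiber of $\rg(X,\sO/p)\to\rg(Y,\sO/p)$.

\begin{lemma}\label{devissage}
\begin{enumerate}
\item Let $(X,Y)$ be preperfectoid. If $H^i\Coh(X,Y)=0$, then $H^iD(X,Y)=0$.
\item A morphism of preperfectoid pairs that induces a quasi-isomorphism on $\Coh$ induces one on $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Filtering $\Z/p^n$, we may assume that $n=1$. Let $\Spec B$ be an affine open in a preperfectoid scheme. The ring $B\otimes\Z_{(p)}$ is torsion free over the valuation ring $V_0\otimes\Z_{(p)}$, so $B/p$ is flat over $V_0/p$. Its relative Frobenius is the isomorphism $B/\varpi\to B/p$. Hence $L_{(B/p)/(V_0/p)}=0$ \cite[6.5.13]{GR}. Since $V_0/p=\F_p[x^{1/p^\infty}]/(x)$, we get a functorial isomorphism $L_{(B/p)/\F_p}\simeq B/p[1]$. Therefore $\wedge^jL_{(B/p)/\F_p}[-j]$ is the $j$-th divided power of a free module of rank one, and is functorially isomorphic to $B/p$. So every graded piece of the filtration on $D(X,Y)$ is $\Coh(X,Y)$. Both claims follow.
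\end{proof}

An absolutely integrally closed domain $B\supset V_0$ has $B/\varpi\simeq B/p$: surjectivity is clear, and injectivity follows from normality. In particular $\Spec V$ is preperfectoid. By the lemma, $D(\Spec V)=A$ is concentrated in degree $0$. As this also holds for $n=1$, $A$ is flat over $\Z/p^n$.

An {\em excision} is an integral morphism $g:(X',Y')\to(X,Y)$ of admissible pairs such that $I_Y\to g_*I_{Y'}$ is an isomorphism. Then $Y'=g^{-1}(Y)$, and $g$ is an isomorphism outside $Y$. On \'etale sheaves, direct image by an integral morphism is exact and commutes with base change \cite[VIII]{SGA}. So an excision induces isomorphisms on relative \'etale cohomology with constant coefficients, both for the schemes and for their generic fibers. An excision of preperfectoid pairs also induces a quasi-isomorphism on $\Coh$, hence on $D$.

\subsection{Acyclic covers}
We state Bhatt's theorem on killing coherent cohomology by finite covers after passage to the limit over the covers.

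\begin{theorem}[{Bhatt, \cite[Th. 3.1]{Bh3}}]\label{bhatt}
Let $Z$ be a reduced irreducible projective $R$-scheme that dominates $\Spec R$, and let $Z^+$ be its normalization in an algebraic closure of its function field. Then $H^0(Z^+,\sO)/p\to\rg(Z^+,\sO/p)$ is a quasi-isomorphism.
\end{theorem}

We call a preperfectoid scheme $T$ {\em acyclic} if there is a continuous map from $T$ to a profinite set $S$ such that $\sC(S,V/p)\to\rg(T,\sO/p)$ is a quasi-isomorphism. Lemma \ref{devissage}, applied to $T\to\Spec\sC(S,V)$, then gives
\begin{equation}\label{DT}
D(T)\simeq\sC(S,A).
\end{equation}
A finite disjoint union of acyclic schemes is acyclic.

\begin{lemma}\label{covers}
Every admissible scheme $X$ receives an integral morphism $T\to X$ with $T$ acyclic and $T_\eta\to X_\eta$ surjective.
\end{lemma}
\begin{proof}
Let $Q$ be the product, over all $x\in X_\eta$, of algebraic closures of the residue fields $\kappa(x)$. Distributing the points among finitely many affine opens, we get a surjection $\Spec Q\to X_\eta$. The space $S=\Spec Q$ is profinite. Its local rings $Q_s$ are ultraproducts of algebraically closed fields, so they are algebraically closed fields.

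Let $T$ be the normalization of $X$ in $\Spec Q$. It is integral over $X$, and $T_\eta\to X_\eta$ is surjective. The idempotents of $Q$ define a map $T\to S$. Integral closure commutes with filtered colimits, so the fiber $T_s$ is the normalization of $X$ in $\Spec Q_s$. Since $X$ is integral over some $\PP^r_R$, we have $T_s=Z^+$, where $Z\subset\PP^r_R$ is the closure of the image of $\Spec Q_s$. Thus $T_s$ is preperfectoid. The domain $H^0(T_s,\sO)$ contains $V$ and is integral over $R$, so it equals $V$. By Theorem \ref{bhatt}, $\rg(T_s,\sO/p)=V/p$. The conditions that define an acyclic scheme can be checked on stalks over $S$, and we have just checked them.
\end{proof}

\subsection{The period morphism}\label{sec-per}
Let $\mathcal S$ be the category of projective $V$-schemes of finite presentation. For a $\Z/p^n$-module $B$, let $\mathrm{Et}_B$ be the presheaf $X\mapsto\rg_{\et}(X_\eta,B)$ on $\mathcal S$.

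\begin{proposition}\label{poincare}
Evaluation at $\Spec V$ identifies the space of $\Z/p^n$-linear natural transformations $D\to\mathrm{Et}_B$ with the set $\Hom(A,B)$. The transformation $\per:D\to\mathrm{Et}_A$ that corresponds to the identity is multiplicative.
\end{proposition}
\begin{proof}
Take as coverings in $\mathcal S$ the finite families of finite morphisms that are jointly surjective on generic fibers. Then $\mathrm{Et}_B$ is a hypersheaf, by cohomological descent. Let $\underline A$ be the constant presheaf. We claim that $\underline A\to D$ is an isomorphism on cohomology sheaves.

Let $X\in\mathcal S$ and let $T\to X$ be as in Lemma \ref{covers}. Write $T$ as a limit of finite $X$-schemes $X_\lambda$ of finite presentation. Each $X_\lambda\to X$ is a covering. By (\ref{DT}), a class in $H^jD(X)$ vanishes on some $X_\lambda$ if $j\neq0$, and becomes a locally constant $A$-valued function on some $X_\lambda$ if $j=0$. If a nonzero element of $A$ vanishes in $H^0D(X)$, then $S$ is empty, and so the empty family covers $X$. This proves the claim.

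So maps $D\to\mathrm{Et}_B$ are the same as maps $\underline A\to\mathrm{Et}_B$, that is, as maps $A\to\mathrm{Et}_B(\Spec V)=B$. If $\sharp$ denotes hypersheafification, $\per$ is the composition of algebra maps $D\to D^\sharp\simeq\underline A^\sharp\to\mathrm{Et}_A$.
\end{proof}

For a projective pair $(X,Y)$ we apply $\per$ to $(X_V,Y_V)$. As $A$ is flat, we obtain a map
$$H^iD(X,Y)\to H^i_{\et}(X_{\ovk},Y_{\ovk};\Z/p^n)\otimes A,$$
which we pair with $H_i(X,Y)$. The pairing satisfies (R1)--(R3) by naturality. This defines $\per:\sP\to A$.

\begin{lemma}\label{beil}
Let $R=W$. Then $\per$ is induced by Beilinson's crystalline period morphism if $m=\infty$, and by his de Rham period morphism if $m<\infty$.
\end{lemma}
\begin{proof}
Let $X\in\mathcal S$. The semistable pairs $(U,\overline U)$ over $\ovk$ with a $V$-morphism $\overline U\to X$ form a base for the $h$-topology of $X_\eta$ \cite[2.5]{B1}. The complex $D(X)$ maps naturally to their log-crystalline cohomology modulo $p^n$ if $m=\infty$, and to their log derived de Rham cohomology modulo $(p^n,F^m)$ otherwise. So it maps to the cohomology of the associated $h$-sheaf on $X_\eta$. Beilinson's Poincar\'e Lemmas \cite[3.3]{B1}, \cite[2.3]{B2} identify the latter with $\mathrm{Et}_A(X)$, and his period morphisms are defined by this identification. The resulting transformation $D\to\mathrm{Et}_A$ is the identity on $\Spec V$. By Proposition \ref{poincare} it equals $\per$.
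\end{proof}

\section{Relations between periods}
We first extend the formal rules to admissible pairs. We then replace any pair by one made of cells and prove Theorems \ref{main1} and \ref{main2}.

\subsection{Symbols of admissible pairs}
\begin{lemma}\label{limit}
There is a unique way to define $[X,Y,\gamma,\omega]\in\sP$ for admissible pairs so that
$$[X,Y,\gamma,f^*\omega_0]=[X_0,Y_0,f_*\gamma,\omega_0]$$
for every $R$-morphism $f$ to a projective pair $(X_0,Y_0)$. Here $f_*$ is induced by $X_\eta\to X_0\otimes_R\ovk$. These symbols satisfy {\rm(R1)}, {\rm(R3)}, and {\rm(R2)} for $V$-morphisms.
\end{lemma}
\begin{proof}
The scheme $X$ is the spectrum of a quasi-coherent algebra on $\PP^r_R$ that is the union of its finite subalgebras. Let $X_\lambda$ be their spectra and let $Y_\lambda\subset X_\lambda$ be the schematic image of $Y$. Then $(X,Y)$ is the limit of the projective pairs $(X_\lambda,Y_\lambda)$, and every $\omega$ comes from one of them. Any two morphisms from $(X,Y)$ to projective pairs factor through a common $(X_\lambda,Y_\lambda)$. Two classes on this pair that agree on $(X,Y)$ agree at a later stage. So (R2) shows that the symbol is well defined. Each instance of (R1)--(R3) involves finitely many morphisms and de Rham classes, and these descend to projective pairs in the same way.
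\end{proof}

In particular we have a homomorphism
$$\iota:A\to\sP,\qquad\iota(a)=[\Spec V,\emptyset,1,a].$$
If $a$ comes from a finite $R$-algebra $R'\subset V$, naturality of $\per$ for the section $\Spec V\to\Spec(R'\otimes_RV)$ gives
\begin{equation}\label{section}
\per(\iota(a))=a .
\end{equation}

\subsection{Cellular approximation}
Let $\Delta^k=\Proj\Z[t_0^{1/p^\infty},\dots,t_k^{1/p^\infty}]$ be the limit of copies of $\PP^k_\Z$ under the maps $t_j\mapsto t_j^p$. Its $j$-th face is the copy of $\Delta^{k-1}$ on which all positive powers of $t_j$ vanish. Let $\partial\Delta^k$ be the union of the faces; it is empty for $k=0$. For $k\geq1$, let $\Lambda^k$ be the union of the faces with $j\geq1$.

\begin{lemma}\label{simplex}
Let $C$ be acyclic.
\begin{enumerate}
\item The schemes $C\times\Delta^k$, $C\times\partial\Delta^k$, and $C\times\Lambda^k$ are preperfectoid.
\item The inclusion of the $0$-th face $C\times(\Delta^{k-1},\partial\Delta^{k-1})\to C\times(\partial\Delta^k,\Lambda^k)$ is an excision.
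\item $D(C\times(\Delta^k,\partial\Delta^k))$ has no cohomology in degrees $>k$, and $D(C\times(\Delta^k,\Lambda^k))=0$.
\item $\rg_{\et}(\Delta^k_{\ovk},\Z/p^\nu)=\Z/p^\nu$ for every $\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the standard charts the rings and ideals in question have bases of monomials, and raising to the $p$-th power permutes each basis. This gives (1). In (2), the two homogeneous ideals are spanned by the monomials that involve all of $t_1,\dots,t_k$ and do not involve $t_0$.

By Lemma \ref{devissage} it suffices to prove (3) for $\Coh$. By the K\"unneth formula these complexes are tensor products of $\sC(S,V/p)$ with colimits of copies of $\rg(\PP^k_{\F_p},\sO(-k-1))$ and of $\rg(\PP^k_{\F_p},\sO(-k))$, respectively. The first is in degree $k$ and the second is zero. Finally, (4) holds because the transition maps multiply the hyperplane class by $p$.
\end{proof}

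\begin{proposition}\label{cells}
Let $(X,Y)$ be an admissible pair and let $i\geq0$. There are closed immersions of preperfectoid schemes $J_{-1}\subset J_0\subset\dots\subset J_i$ and a morphism $f:(J_i,J_{-1})\to(X,Y)$ with the following properties.
\begin{enumerate}
\item For $0\leq k\leq i$ there is an excision $C_k\times(\Delta^k,\partial\Delta^k)\to(J_k,J_{k-1})$ with $C_k$ acyclic.
\item For every $\nu$, the map $f^*$ is injective on $H^i_{\et}(X_\eta,Y_\eta;\Z/p^\nu)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) {\em The hypercovering.} We use the inductive construction of split simplicial schemes \cite[6.2]{De} to build $T_\bullet$ over $X$ and a simplicial subscheme $T^Y_\bullet$ over $Y$. Suppose that both are defined in degrees $<k$. Apply Lemma \ref{covers} to the $k$-th term of the coskeleton of $T^Y_\bullet$ over $Y$, and to that of $T_\bullet$ over $X$. Call the resulting schemes $N^Y_k$ and $N'_k$. Take $N^Y_k$ and $N^Y_k\sqcup N'_k$ as the nondegenerate parts of $T^Y_k$ and $T_k$.

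Then $T_k=T^Y_k\sqcup C_k$ with both pieces acyclic, and $\pi_k:T_k\to X$ is integral. On generic fibers, $T_\bullet\to X$ and $T^Y_\bullet\to Y$ are hypercoverings for integral surjections. By cohomological descent (\cite[5.3.5]{De}, \cite[VIII]{SGA}), the sequence
\begin{equation}\label{descent}
0\to\Z/p^\nu\to\pi_{0*}\Z/p^\nu\to\pi_{1*}\Z/p^\nu\to\cdots
\end{equation}
is exact on $X_\eta$. The same holds for $Y$.

(ii) {\em The realization.} From now on we forget the degeneracies and the terms of degree $>i$. Let $\mathbb P=\Proj\Z[e_1,\dots,e_{i+1}]$, with $\deg e_a=a$. The elementary symmetric functions of $t_0,\dots,t_k$ define integral morphisms $\Delta^k\to\mathbb P$, $k\leq i$, which are compatible with the faces. So $T_k\times\Delta^k$ is integral over the admissible scheme $X\times\mathbb P$. We view all structure sheaves below as algebras on $X\times\mathbb P$.

Let $T'=(T'_k)_{k\leq i}$ be a family of open and closed acyclic subschemes $T'_k\subset T_k$ that is stable under the face maps $d_j$. Let $J(T')$ be the relative spectrum of the algebra
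$$\Big\{(\phi_k)\in\prod_{k\leq i}\sO_{T'_k\times\Delta^k}\ :\ \phi_k|_{j\text{-th face}}=(d_j\times\mathrm{id})^*\phi_{k-1},\quad k\geq1,\ 0\leq j\leq k\Big\}.$$
It is integral over $X\times\mathbb P$, hence admissible. Suppose that $T''$ is obtained from $T'$ by adding a piece $C\subset T_k$ whose faces lie in $T'_{k-1}$. A function on $C\times\partial\Delta^k$ is the same as a family of functions on the faces that agree on the intersections. Thus there is an exact sequence
$$0\to\sO_{J(T'')}\to\sO_{J(T')}\times\sO_{C\times\Delta^k}\to\sO_{C\times\partial\Delta^k}\to0 ,$$
in which the last map is a difference of algebra maps. It shows that $J(T')$ is closed in $J(T'')$ and that
$$C\times(\Delta^k,\partial\Delta^k)\to(J(T''),J(T'))$$
is an excision. The last term is $p$-torsion free, so the sequence stays exact modulo $\varpi$ and modulo $p$. By induction and Lemma \ref{simplex}(1), every $J(T')$ is preperfectoid.

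Set $J_{-1}=J(T^Y)$, and obtain $J_k$ from $J_{k-1}$ by adding $C_k$. Then $J_i=J(T)$. The projection $f:J_i\to X$ maps $J_{-1}$ to $Y$, and (1) holds.

(iii) {\em Cohomology.} We work on generic fibers. Filter $J(T)$ by the realizations of the skeleta of $T$. By Lemma \ref{simplex}(4), $\Delta^k$ and all its faces have the cohomology of a point. So $(\Delta^k,\partial\Delta^k)$ has the cohomology of a topological simplex relative to its boundary. By excision, the $k$-th graded piece of $\mathrm Rf_*\Z/p^\nu$ is $\pi_{k*}\Z/p^\nu[-k]$. As for a cell complex, the boundary maps are the alternating sums of the face maps. Hence the cohomology sheaves of $\mathrm Rf_*\Z/p^\nu$ are those of the complex
$$\pi_{0*}\Z/p^\nu\to\dots\to\pi_{i*}\Z/p^\nu .$$
By (\ref{descent}), the cone of $\Z/p^\nu\to\mathrm Rf_*\Z/p^\nu$ lies in degrees $\geq i$. So does the cone of $\rg_{\et}(X)\to\rg_{\et}(J_i)$, and likewise that of $\rg_{\et}(Y)\to\rg_{\et}(J_{-1})$. The cone of $\rg_{\et}(X,Y)\to\rg_{\et}(J_i,J_{-1})$ is the fiber of a map between these two, so it also lies in degrees $\geq i$. This proves (2).
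\end{proof}

\subsection{Periods modulo $p^n$}\label{sec-main}
\begin{proof}[Proof of Theorem \ref{main1}]
By (\ref{section}) it suffices to show that $\iota$ is surjective. Take a symbol of degree $i\geq0$. By Lemma \ref{limit} it equals a symbol on the base change of its pair to $V$.

(i) {\em Reduction to a cell.} Apply Proposition \ref{cells}. As $\Z/p^n$ is self-injective, $f_*$ is surjective on $H_i$. By (R2) our symbol is of the form $[J_i,J_{-1},\gamma,\omega]$. By excision and Lemma \ref{simplex}(3), $H^iD(J_k,J_{k-1})=0$ for $k<i$. Hence $H^iD(J_{i-1},J_{-1})=0$, and $\omega$ is the image of a class
$$\omega_1\in H^iD(J_i,J_{i-1}).$$
Rule (R2) for $(J_i,J_{-1})\to(J_i,J_{i-1})$ turns the symbol into one on $(J_i,J_{i-1})$. An excision is bijective on homology, so (R2) turns this into a symbol of degree $i$ on $C\times(\Delta^i,\partial\Delta^i)$, where $C=C_i$.

(ii) {\em Stokes' formula.} Consider a symbol of degree $k\geq1$ on $C\times(\Delta^k,\partial\Delta^k)$, with classes $\gamma$ and $\omega$. Since $D(C\times(\Delta^k,\Lambda^k))=0$, we have
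$$\omega=\delta\omega_2,\qquad\omega_2\in H^{k-1}D(C\times(\partial\Delta^k,\Lambda^k)).$$
By (R3) the symbol equals $[C\times\partial\Delta^k,C\times\Lambda^k,\partial\gamma,\omega_2]$. By Lemma \ref{simplex}(2) and (R2), this is a symbol of degree $k-1$ on $C\times(\Delta^{k-1},\partial\Delta^{k-1})$. After $i$ such steps we reach a symbol $[C,\emptyset,\gamma,\omega]$ of degree $0$.

(iii) {\em Degree $0$.} By (\ref{DT}), $C$ is a finite disjoint union of open subschemes $C^{(l)}$ on which $\omega$ is the pullback of a constant $a_l\in A$. Write $\gamma=\sum\gamma_l$ with $\gamma_l\in H_0(C^{(l)})$. Apply (R2) to $C^{(l)}\to C$ and to $C^{(l)}\to\Spec V$. We get
$$[C,\emptyset,\gamma,\omega]=\iota\Big(\sum_l\gamma_l(1)\,a_l\Big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{univ}]
The assignment is a homomorphism $\sP\to B$, and $u$ must be its composition with $\iota=\per^{-1}$. So $u(a)$ is the integral of a representative of $a$ over the given $\ovk$-point of a finite $R$-algebra $R'\subset V$. This description gives the last two claims.
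\end{proof}

\subsection{The ring $\Bdr$}\label{sec-dR}
Let $R=W$ and $m<\infty$. For a $W$-scheme $X$ set
$$E(X)=\rg(X,\dR_{X/W}/F^m),$$
without $p$-adic completion, and define $E(X,Y)$ as a fiber. This functor turns limits into colimits. Since $L_{W/\Z}\otimes^L\F_p=0$, we have $E\otimes^L\Z/p^n=D$. Let $A_m=\Acr/F^m$. It is an open bounded lattice in the Banach space $\Bdr/F^m$.

Let $(X,Y)$ be a projective pair over $W$. Pulling back to smooth projective hypercoverings of the generic fibers, and using the strictness of the Hodge filtration \cite{De}, we get a map
\begin{equation}\label{lattice}
H^iE(X,Y)\to H^i_{\dR}(X_K,Y_K)/F^m .
\end{equation}
It commutes with pullbacks and with $\delta$. Its image is the lattice used in the definition of $\sL_m$. The map is surjective after inverting $p$, because in characteristic $0$ the Hodge-completed derived de Rham complex computes algebraic de Rham cohomology \cite[Sec. 4]{Bh2}. Every projective pair over $K$ has a model, so
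\begin{equation}\label{span}
\sP_{\Q}=\sL_m[1/p].
\end{equation}

\begin{lemma}\label{colmez}
The complex $E(\Spec V)$ is a module $M$ in degree $0$, and $M/p^n\simeq A_m/p^n=A$.
\end{lemma}
\begin{proof}
The $p$-adic completion of $E(\Spec V)$ is $A_m$, and $E(\Spec V)[1/p]=\ovk$. So $E(\Spec V)$ is the fiber of
$$A_m\oplus\ovk\to\Bdr/F^m .$$
The map on $\ovk$ is a $K$-algebra map that lifts the inclusion of $\ovk$ in its completion, so it is the usual one. Its image is dense by Colmez's theorem \cite{Co}. Hence the displayed map is surjective.
\end{proof}

\begin{lemma}\label{lift}
Let $C$ be acyclic and let $P$ be a preperfectoid pair that receives an excision from $C\times(\Delta^k,\partial\Delta^k)$. Then $H^kE(P)\to H^kD(P)$ is surjective.
\end{lemma}
\begin{proof}
The functor $E$ satisfies \'etale descent, since its finitely many graded pieces do. So on $V$-schemes there is a natural map $\rg_{\et}(P;M)\to E(P)$. Here we take the cohomology of the pair itself, not of its generic fiber. We show, by induction on $k$, that $H^k_{\et}(P;M)\to H^kD(P)$ is surjective.

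Both sides are invariant under excisions, so we may assume that $P=C\times(\Delta^k,\partial\Delta^k)$. For $k=0$, the map $\sC(S,M)\to\sC(S,A)$ is surjective by Lemma \ref{colmez}. For $k\geq1$, the inductive hypothesis applies to $P'=C\times(\partial\Delta^k,\Lambda^k)$ in degree $k-1$. The map $\delta:H^{k-1}D(P')\to H^kD(P)$ is surjective and compatible with $\delta$ in \'etale cohomology. This gives the claim for $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\overline{\sL}$ be the quotient of $\sL_m$ by the subspace spanned by the symbols with $\omega\in F^m$. Then $\overline{\sL}/p^n=\sL_m/p^n$. For an admissible pair, let $H_i(X,Y;\Z_p)$ be the Pontryagin dual of $H^i_{\et}(X_\eta,Y_\eta;\Q_p/\Z_p)$. Using (\ref{lattice}) and the proof of Lemma \ref{limit}, we attach a symbol in $\overline{\sL}$ to each $\gamma\in H_i(X,Y;\Z_p)$ and $\omega\in H^iE(X,Y)$. These symbols generate $\overline{\sL}$ and satisfy (R1)--(R3). In particular we have $\iota:M\to\overline{\sL}$.

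We repeat the argument of Section \ref{sec-main} in $\overline{\sL}/p^n$. Homology classes lift to $(J_i,J_{-1})$, since Proposition \ref{cells}(2) holds for all $\nu$. The de Rham classes that had to be chosen were $\omega_1$, the classes $\omega_2$, and the constants $a_l$. At each step we make this choice for the reduction of $\omega$ in $D$, and then lift it to $E$ by Lemma \ref{lift} or Lemma \ref{colmez}. The image of the lift differs from $\omega$ by a class in the kernel of $H^*E\to H^*D$. Such a class is divisible by $p^n$, so it does not change the symbol in $\overline{\sL}/p^n$. We conclude that $\iota:M/p^n\to\sL_m/p^n$ is surjective.

By Lemma \ref{beil}, the de Rham period morphism sends $\overline{\sL}$ to $A_m$, and its composition with $\iota$ is the natural map $M\to A_m$. That map is bijective modulo $p^n$. Hence $\sL_m/p^n\simeq A_m/p^n$ for all $n$. With (\ref{span}) this gives
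$$\sP_{\Q}/p^n\sL_m\ \xrightarrow{\ \sim\ }\ (\Bdr/F^m)/p^nA_m .$$
We have $\sL_{m+1}\subset\sL_m$. The limit of the right-hand side over $m$ and $n$ is $\Bdr$.
\end{proof}

\section{Periods of schemes with good reduction}
In this section $R=W$, $n=1$, and $m=\infty$, so $A=\Acr/p$. We normalize the valuation by $v(p)=1$. By the proof of Lemma \ref{devissage}, the conjugate filtration is a filtration of $A$ by subgroups, $\Fil_0A\simeq V/p$ is a subring, and each $\gr_jA$ is free of rank one over it. We will produce periods in each graded piece.

A smooth projective scheme over a finite unramified extension of $W$ is smooth and projective over $W$. So we may enlarge $k$ by a finite extension whenever we wish. Fix $j\geq0$ and a finite extension $L\subset\ovk$ of $K$. After enlarging $k$, we have $\sO_L=W[\pi]$, where $\pi$ is a root of an Eisenstein polynomial $g$ of degree $e$. Further enlargements keep $g$ Eisenstein and only increase $L$.

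\subsection{A smooth hypersurface with a ramified fixed point}
Let $\Gamma=(\Z/p)^r$, with $r\geq e$ and $q=p^r>j$. It acts on $P=(\PP^1_W)^\Gamma$ by permuting the coordinates $x_\sigma$, $\sigma\in\Gamma$. Let $s:P\to\PP^q_W$ be the map that multiplies linear forms. Near the origin it is given by the elementary symmetric functions $s_1,\dots,s_q$. Fix $b>e^2$.

\begin{lemma}\label{hyper}
After enlarging $k$, there is a hypersurface in $\PP^q_W$ with affine equation
$$h=g(s_q)+s_1+(\text{terms of degree}\geq b\text{ in }s_1,\dots,s_q)$$
whose preimage $X\subset P$ is smooth over $W$. Moreover, $X$ has a $V$-point $\xi=(\alpha,\dots,\alpha)$ with $v(\alpha)=1/(qe)$ and $\alpha^q\equiv\pi\pmod p$.
\end{lemma}
\begin{proof}
We use forms of degree $b+1$. It suffices to make the special fiber smooth and then lift the equation. At the origin of $P$ the differential of $h\circ s$ is $\sum dx_\sigma\neq0$.

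Let $x$ be another geometric point of the special fiber, with exactly $c$ distinct coordinates. Such points form a variety of dimension $c$. The rank of $ds$ at $x$ is at least $c$. Indeed, let $f$ be the binary form $s(x)$, with distinct linear factors $\ell_1,\dots,\ell_c$. Moving one factor gives the tangent vector $f\ell'_a/\ell_a$, with $\ell'_a$ not proportional to $\ell_a$. These $c$ forms and $f$ are linearly independent, as one sees by dividing by $f$ and looking at the poles.

The point $s(x)$ is not the origin. Forms of degree $b+1$ that vanish to order $b$ at the origin realize every $1$-jet at $s(x)$. So being singular at $x$ imposes at least $c+1$ independent conditions on $h$. Hence a general $h$ over $\overline k$ gives a smooth special fiber.

Let $\phi\in W[x]$ be the restriction of $h\circ s$ to the diagonal, where $s_a=\binom qax^a$. These binomial coefficients are divisible by $p$ for $0<a<q$. Thus
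\begin{equation}\label{phi}
\phi(x)\equiv x^{qe}\psi(x^q)\pmod p,\qquad\psi\in k[y],\quad\psi(0)=1.
\end{equation}
As $\phi(0)=g(0)$ has valuation $1$, $\phi$ has a root $\alpha$ of valuation $1/(qe)$. At $\xi=(\alpha,\dots,\alpha)$ we have $v(s_1)\geq r$ and $v(s_a)\geq1/e$ for all $a$. The equation $h=0$ gives $v(g(\alpha^q))\geq\min(r,b/e)\geq e$. So $\alpha^q$ is congruent modulo $p$ to one of the $e$ roots of $g$. Replacing $\alpha$ by a conjugate, we may assume that this root is $\pi$.
\end{proof}

\subsection{Localization}
Let $\epsilon\in H^*(\Gamma,\F_p)$ be the product of the Bocksteins of the nonzero elements of $H^1(\Gamma,\F_p)$. It is not a zero divisor, and it restricts to zero on every proper subgroup. For a bounded complex $N$ of $\F_p[\Gamma]$-modules set
$$\tau(N)=H^*(\Gamma,N)[1/\epsilon],\qquad\tau=\tau(\F_p).$$
By Shapiro's lemma, $\tau(N)=0$ if $N$ is a sum of modules induced from proper subgroups.

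We also have $\tau(\rg(U,\mathcal F))=0$ if $\mathcal F$ is an equivariant coherent sheaf on a quasi-projective $k$-scheme $U$ without geometric fixed points. Indeed, by Mayer--Vietoris we may assume that $U=\Spec B$. It then suffices to show that $\epsilon$ is zero in $H^*(\Gamma,B)$. This can be checked over the strict henselizations of $B^\Gamma$. Over each of them $B$ is induced from the stabilizer of a geometric point, which is a proper subgroup.

The point $\xi$ is fixed by $\Gamma$. It gives a map
$$\xi^*:H^*(\Gamma,\Fil_jD(X))\to H^*(\Gamma,\F_p)\otimes\Fil_jA .$$

\begin{proposition}\label{local}
There is a basis $u_j$ of $\gr_jA$ over $V/p$ with the following property. For every $c\in\sO_L/p$ there are $N\geq0$ and $\omega\in H^*(\Gamma,\Fil_jD(X))$ such that
$$\xi^*\omega\equiv\epsilon^N\otimes c\,u_j\pmod{\Fil_{j-1}}.$$
\end{proposition}
\begin{proof}
Let $\mathbb A=\Spec k[x_\sigma][1/\psi(s_q)]$ and let $U=X_k\cap\mathbb A$. It is cut out by the invariant function $\Phi=h\circ s$. By (\ref{phi}) the origin is the only fixed point of $U$. Apply Mayer--Vietoris to $U$ and $X_k\setminus\{0\}$. Their intersection has no fixed points, so $\tau(\Fil_jD(X))\to\tau(\Fil_j\dR_{U/\F_p})$ is surjective. The reduction of $\xi$ factors through $U$. Hence we may work on $U$.

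(i) {\em Functions.} The group $\Gamma$ permutes the monomials in the $x_\sigma$, and the fixed ones are the powers of $s_q$. So restriction to the diagonal identifies $\tau(\sO(\mathbb A))$ with $\tau\otimes k[y][1/\psi(y)]$, where $y=x^q$. Here $\Phi$ acts as $y^e\psi(y)$. It follows that
$$\tau(\sO(U))=\tau\otimes k[y]/(y^e).$$
The point $\xi$ sends $y$ to $\pi$. So $\tau(\sO(U))\to\tau\otimes V/p$ is injective, with image $\tau\otimes\sO_L/p$.

(ii) {\em Forms.} Let $a\leq j$. The transitivity triangle for $U\to\mathbb A$ filters $\wedge^aL_{U/\F_p}$, with graded pieces $\Omega^l_{\mathbb A}\otimes\wedge^{a-l}L_{U/\mathbb A}$. For $0<l<q$ no subset of $\Gamma$ with $l$ elements is stable under $\Gamma$. So the pieces with $l>0$ are sums of modules induced from proper subgroups. As $L_{U/\mathbb A}=\sO_U\Phi[1]$, we obtain
$$\tau(\wedge^aL_{U/\F_p}[-a])\ \xrightarrow{\ \sim\ }\ \tau(\wedge^aL_{U/\mathbb A}[-a])=\tau(\sO(U))\,\Phi^{[a]} .$$

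Write $V/p=V^\flat/I$, where $V^\flat$ is the tilt of $V$, a perfect valuation ring. Lift $\alpha$ modulo $p$ to $\alpha^\flat\in V^\flat$. The $\Gamma$-invariant map $\sO(\mathbb A)\to V^\flat$, $x_\sigma\mapsto\alpha^\flat$, lifts $\xi$. By (\ref{phi}) it sends $\Phi$ to an element of valuation $1$, that is, to a generator of $I$. Now
$$L_{(V/p)/\F_p}=L_{(V/p)/V^\flat}=I/I^2[1].$$
So the map $\wedge^aL_{U/\F_p}[-a]\to\gr_aA$ factors through $\wedge^aL_{U/\mathbb A}[-a]$, and it sends $\Phi^{[a]}$ to a basis $u_a$. By (i), the map
$$\tau(\gr_a\dR_{U/\F_p})\to\tau\otimes\gr_aA$$
is injective, with image $\tau\otimes(\sO_L/p)u_a$.

(iii) {\em Degeneration.} We show by induction on $a\leq j$ that $\tau(\Fil_a\dR_{U/\F_p})$ injects into $\tau\otimes\Fil_aA$ and surjects onto $\tau(\gr_a\dR_{U/\F_p})$. The connecting map $\tau(\gr_a)\to\tau(\Fil_{a-1})$ is zero for $A$, on which $\Gamma$ acts trivially. By injectivity for $a-1$ it is zero for $U$ as well. This gives surjectivity for $a$, and injectivity then follows from (ii). The case $a=j$ proves the proposition, after multiplication by a power of $\epsilon$.
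\end{proof}

\subsection{Passage to a smooth projective scheme}
\begin{proof}[Proof of Theorem \ref{main3}]
Let $G\subset A$ be the subgroup generated by the periods in the theorem. It is a subring, since $\per$ is multiplicative and we may take products of schemes.

Let $c$, $N$, and $\omega$ be as in Proposition \ref{local}. We may take $\omega$ homogeneous of degree $d=\deg\epsilon^N$. After enlarging $k$, Serre's construction \cite[Sec. 20]{Se} gives a smooth complete intersection of dimension $>d$ with a free action of $\Gamma$. It is cut out by invariant forms in the projective space of a sum of regular representations. We lift the forms to invariant forms over $W$ and call the resulting scheme $\widetilde Z$. Set $Z=\widetilde Z/\Gamma$. By the weak Lefschetz theorem and the projective bundle formula, the map
$$H^d(\Gamma,\F_p)\to H^d_{\et}(Z_{\ovk},\F_p)$$
is injective. Choose $\gamma\in H_d(Z)$ with $\gamma(\epsilon^N)=1$.

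The scheme $X'=(X\times\widetilde Z)/\Gamma$ is smooth and projective over $W$. By \'etale descent, $\omega$ defines a class $\omega'\in H^d_{\dR}(X'_k/k)$. The fixed point $\xi$ defines a morphism $z:Z_V\to X'_V$. The image of $z^*\omega'$ in $H^d(\Gamma,D(\widetilde Z_V))$ is the pullback of $\xi^*\omega\in H^d(\Gamma,A)$ along $\widetilde Z_V\to\Spec V$. The transformation $\per$ is natural and is the identity on $\Spec V$. So $\per(z^*\omega')$ is the image of $\xi^*\omega$ in
$$H^d(\Gamma,\rg_{\et}(\widetilde Z_{\ovk},A))=H^d_{\et}(Z_{\ovk},A).$$
It follows that
$$\int_{z_*\gamma}\omega'=(\gamma\otimes\mathrm{id})(\xi^*\omega)$$
lies in $\Fil_jA$ and has image $c\,u_j$ in $\gr_jA$.

Take $j=0$, so that $u_0=1$, and let $L$ and $c$ vary. We find that $G$ contains $\Fil_0A$. For any $j$, take $c=1$. We find that $G$ contains an element of $\Fil_jA$ that generates $\gr_jA$ over $\Fil_0A$. Since $G$ is a ring, it contains every $\Fil_jA$, by induction on $j$. Hence $G=A$.
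\end{proof}

\end{document}
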